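\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hy}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\epsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\title[Nearly Fuchsian surface subgroups of rank one lattices]
{Nearly Fuchsian surface subgroups of polynomial genus in rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

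\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice, cocompact or not, in the isometry group of a rank one
symmetric space of dimension at least three. We show that for all small $\e>0$,
$\Gamma$ contains a Zariski dense, convex cocompact, closed surface subgroup that
is within $\e$ of being Fuchsian and has genus at most $\e^{-C(\Gamma)}$. This
extends the theorem of Kahn and Wright from cusped hyperbolic three manifolds to
all dimensions and all rank one geometries, and makes it effective. In dimension
three we show that the genus bound is optimal up to the exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{Main result.}
Let $X$ be a rank one symmetric space of noncompact type with $\dim X\ge 3$: a
real, complex or quaternionic hyperbolic space, or the Cayley plane. Scale it so
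that its largest sectional curvature is $-1$, and let $G$ be the identity
component of its isometry group. Fix a totally geodesic plane $\Hy^2\subset X$ of
curvature $-1$ and a point $o\in\Hy^2$. When $X=\Hy^n$, call a subgroup of $G$
\emph{$K$-quasi-Fuchsian} if a $K$-quasiconformal homeomorphism of
$\partial\Hy^n$ conjugates it to a cocompact Fuchsian group in
$\SO_0(2,1)<G$.

\begin{theorem}\label{main}
For every lattice $\Gamma<G$ there is a constant $C$ with the following property.
Let $0<\e<1/2$, and let $g\in G$ satisfy $d(go,\Gamma o)\le\log(1/\e)$. Then there
are a closed oriented hyperbolic surface $\Delta\bs\Hy^2$ of genus at most
$\e^{-C}$, an injective homomorphism $\rho\colon\Delta\to\Gamma$, and a smooth
$\rho$-equivariant map $f\colon\Hy^2\to X$, such that:
\begin{enumerate}
\item $f$ is a $(1+\e)$-bi-Lipschitz embedding whose second fundamental form has
norm at most $\e$;
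\item for all $\zeta\in\partial\Hy^2$, the points $\partial f(\zeta)$ and $g\zeta$
subtend an angle at most $\e$ at $go$;
\item $\rho(\Delta)$ is Zariski dense in $G$;
\item if $X=\Hy^n$, then $\rho(\Delta)$ is $(1+\e)$-quasi-Fuchsian.
\end{enumerate}
\end{theorem}

By (1), $\rho(\Delta)$ is convex cocompact, so it has no parabolics. By (2) and
(4), for every finite volume hyperbolic $n$-manifold with $n\ge3$ and every $K>1$,
each round circle is a limit of limit sets of $K$-quasi-Fuchsian surface
subgroups. For cusped manifolds with $n=3$, this is the ubiquity theorem of Kahn
and Wright \cite[Theorem 1.1]{KW}. In that dimension we also prove that
polynomial growth of the genus cannot be avoided.

\begin{theorem}\label{lower}
For every lattice $\Gamma<\PSL_2(\C)$ there is $c>0$ such that, for $0<\e<1$,
every $(1+\e)$-quasi-Fuchsian closed surface subgroup of $\Gamma$ that preserves
no round circle has genus at least $\e^{-c}$.
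\end{theorem}

\head{Related results.}
For cocompact lattices the existence of surface subgroups is known. It is due to
Kahn and Markovi\'c for $\Hy^3$ \cite{KM1}, to Hamenst\"adt for all $X$ other than
$\Hy^{2m}$ \cite{Ha}, and to Kahn and Rao for $\Hy^{2m}$ \cite{KR}. Kahn, Labourie
and Mozes treat cocompact lattices in many groups of higher rank \cite{KLM}.

In cusped three manifolds, closed quasi-Fuchsian surfaces were found by Masters
and Zhang \cite{MZ} and by Baker and Cooper \cite{BC}. Cooper and Futer proved
that they are ubiquitous \cite{CF}, and Kahn and Wright proved this with $K$
arbitrarily close to $1$. More recently, Han, Rao and Wan have counted such
subgroups \cite{HRW}, and Lafont, Rao and Sun have constructed surface subgroups
with prescribed finite quotients \cite{LRS}.

Less was known for cusped manifolds of higher dimension. Han, Rao and Wan predict
that every finite volume hyperbolic $n$-manifold has a surface subgroup without
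accidental parabolics \cite[Introduction]{HRW}, and Theorem \ref{main} confirms
this. Zariski dense surface subgroups of nonuniform lattices in $\SO_0(n,1)$,
$n\ge4$, were found in one commensurability class per dimension by Douba
\cite{Do}, and in all arithmetic cases by Edelman-Mu\~noz and Zshornack
\cite{EZ}. The surfaces of \cite{EZ} are doubled along cusps and so carry
parabolics. Theorem \ref{main} needs neither arithmeticity nor parabolics.

To our knowledge Theorem \ref{main} is new for nonuniform lattices whenever
$\dim X\ge4$, even without the genus bound, and the genus bound is new already
for cusped three manifolds. The closest effective result is Luo's polynomial
bound in the Ehrenpreis conjecture for closed surfaces \cite{Lu}. Luo also works
with pants whose errors are exponentially small in the cuff length, and proves a
lower bound for arithmetic surfaces from a gap between traces. Theorem
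\ref{lower} is in the same spirit.

\head{The good pants method.}
Kahn and Markovi\'c use mixing to produce pairs of pants whose cuffs have length
close to $2R$. Each pants meets each of its cuffs in a certain position, its
foot. If the feet on every closed geodesic are distributed symmetrically enough,
Hall's marriage theorem pairs them off with little bending and with a shear close
to $1$. We follow this plan. The weighted connections and the doubling trick below
come from \cite{KM1}, and the group-theoretic description of feet is close to that
of \cite{KLM}.

With cusps, pants that rise above a cutoff height $H$ must be discarded. Kahn and
Wright replace each of them by an umbrella, a recursively built tree of
``hamster wheels'' that bends away from the cusp. They then randomize its
boundary, in the sense of \cite{KM2}. The wheels, the replacement and the
randomization are their ideas, and we use all three.

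\head{One wheel in place of an umbrella.}
A wheel in \cite{KW} has $R$ inner cuffs, at bounded distance from its rim. Ours
has about $e^{3H/2}$ of them, which puts them at distance about $3H/2$ from the
rim. A random perturbation of the collar of the rim has left the cusp by that
distance, and its boundary is then spread through the manifold with controlled
density. So a single wheel suffices, with no recursion and no preferred direction
of bending. This is what frees the construction from three dimensional geometry.

\head{The key estimate.}
Let $D$ be the volume entropy of $X$. Up to negligible factors, the proportion of
discarded pants is $e^{-DH}$, and each one costs $e^{3H/2}$ new cuffs. Since
$D\ge2$, the new cuffs are too few to disturb the matching.

Wheels have a second use. The density of feet on a closed geodesic need not be
constant, and may vanish in places. An automorphism of $G$ shows that it has the
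symmetry required for gluing, but Hall's theorem also needs a lower bound. We
obtain one by adding a small uniform supply of wheels along every relevant
geodesic. As a result $\Hy^{2m}$, which was excluded in \cite{Ha} and first
handled in \cite{KR}, needs no separate treatment. Finally, the genus bound comes
from drawing a random sample of pants and wheels, rather than clearing
denominators.

\head{Organization.}
Section \ref{S:comp} defines components and assemblies, and states the local to
global theorem, whose proof is in Appendix \ref{S:app}. Section \ref{S:mix} builds
random components from mixing and finds the distribution of the feet of pants.
Section \ref{S:wheel} constructs the wheels. Theorem \ref{main} is proved in
Section \ref{S:match}, and Theorem \ref{lower} in Section \ref{S:lower}. We assume
exponential mixing and standard facts on rank one geometry, but no earlier surface
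subgroup theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Components and assemblies}\label{S:comp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The group}\label{ss:group}
Let $G_o$ be the stabilizer of $o$, let $\theta$ be the Cartan involution, and
write $\g=\mathfrak k\oplus\mathfrak p$, with $\mathfrak p=T_oX$. Fix a unit vector
$\mathsf a\in T_o\Hy^2$. Put $a_t=\exp(t\mathsf a)$, and let $\xi^\pm$ be the
endpoints of the axis $\{a_to\}$. The eigenspaces of $\ad\mathsf a$ are $\g_k$ for
integers $|k|\le2$. The spaces $\g_{\pm1}$ generate $\g$, and $\dim\g_1\ge2$
because $\dim X\ge3$. Thus
\[
D:=\dim\g_1+2\dim\g_2\ge2 .
\]
A ball of radius $T\ge1$ in $X$ has volume comparable to $e^{DT}$.

Let $U^\pm=\exp(\g_{\pm1}\oplus\g_{\pm2})$, and let $Z=M\times\{a_t\}$ be the group
fixing both $\xi^+$ and $\xi^-$, where $M=Z\cap G_o$. The product map
$Z\times U^+\times U^-\to G$ is an open embedding, and in these coordinates Haar
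measure is a product of Haar measures. Because $\dim X\ge3$, the group $M$ is
connected and is transitive on spheres in $\g_1$.

There is $E\in\g_1$ such that $E,\mathsf a,\theta E$ span the Lie algebra of a
subgroup $L\cong\PSL_2(\R)$ with $Lo=\Hy^2$. We orient $\Hy^2$ and identify $L$
with its unit tangent bundle, so that $1$ corresponds to $\mathsf a$. Right
multiplication by $a_t$ is the geodesic flow. Right multiplication by the
half-turn $w\in L$ about $o$ reverses a vector. Note that $w$ normalizes $M$ and
$Z$.

Choose $j\in M$ with $\Ad(j)E=-E$. It normalizes $L$ and acts on $\Hy^2$ as the
reflection in the axis. Compose $\Ad(j^{-1})$ with the automorphism of $\g$ that
equals $(-1)^k$ on $\g_k$. The result is an automorphism $\sigma$ of $G$ that
commutes with $\theta$, preserves $U^\pm$, and satisfies
\begin{equation}\label{sigma}
\sigma|_L=\mathrm{id},\qquad \sigma(z)=j^{-1}zj\quad(z\in Z).
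\end{equation}
It need not be inner.

Give $G$ the left-invariant Riemannian metric determined by $\theta$ and the
Killing form. It is invariant under $\sigma$ and under right multiplication by
$G_o$. Write $|g|=d(1,g)$ and $B_r=\{|g|\le r\}$. In a product of group elements,
$O(r)$ stands for an element of $B_{Cr}$. For $p=ho\in X$ put
\[
d_p(g,g')=d(gh,g'h).
\]
This does not depend on the choice of $h$, and $d_{p'}\le e^{2d(p,p')}d_p$.

\subsection{Cusps and parameters}
Passing to a subgroup of finite index, we assume that $\Gamma$ is torsion free.
Points of $G$ and of $\Omega=\Gamma\bs G$ are called \emph{frames}. Haar measure is
scaled so that $\Omega$ has volume $1$.

Choose a $\Gamma$-invariant family of horoballs, at distance at least $1$ from each
other, the closure of whose complement is compact modulo $\Gamma$ \cite{GR}. The
family is empty if $\Gamma$ is cocompact. The \emph{height} $\hgt(p)$ is the depth
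of $p$ in the horoball containing it, or $0$ if there is none. The height of a
frame is that of its base point, and the height of a closed geodesic is the maximum
over its points. The stabilizer of each horoball acts cocompactly on its boundary,
which gives the standard estimates
\begin{align}
\operatorname{vol}\{x\in\Omega:\hgt(x)\ge t\}&\le Ce^{-Dt},\label{cuspvol}\\
\#\{\gamma\in\Gamma: d(p,\gamma p')\le T\}&\le Ce^{D(T+\hgt(p'))}.\label{orbit}
\end{align}
Every closed geodesic contains a point of height $0$, and the lengths of closed
geodesics are bounded away from $0$.

We will fix a small $\kappa>0$ depending on $\Gamma$, and then take $R$ to be any
sufficiently large integer. Set
\[
H=\kappa R,\qquad \delta=e^{-\kappa H},\qquad N=\lceil e^{3H/2}\rceil .
\]
The constants $C$ and $c$, and those implicit in $O(\cdot)$, depend on $\Gamma$ but
not on $\kappa$ or $R$. We write
\[
A\lesssim B\quad\text{to mean}\quad A\le\delta^{-C}B=e^{C\kappa H}B .
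\]
For example $R\lesssim1$. Only finitely many exponents $C$ will occur. So if
$\kappa$ is small, each quantity shown below to be $\lesssim e^{-H/10}$ tends to
$0$ as $R\to\infty$.

\subsection{A closing lemma}
We need the following form of the Anosov closing lemma.

\begin{lemma}\label{closing}
Let $r$ be small, let $m_1,m_2\in M$, and let $u_i=b_ia_Rm_ib_i'$ with
$b_i,b_i'\in B_r$. There are $h_1,h_2\in U^-U^+$ and $z_1,z_2\in Z$, all $O(r)$, with
\[
u_1=h_1a_Rm_1z_1h_2^{-1},\qquad u_2=h_2a_Rm_2z_2h_1^{-1}.
\]
Moreover $d(b_ia_t,h_ia_t)=O(r)$ for $0\le t\le R$.
\end{lemma}

\begin{proof}
Give $\partial X$ a Riemannian metric. Each $u_i$ maps a fixed small ball about
$\xi^+$ into itself, is $\frac12$-Lipschitz there, and moves $\xi^+$ by $O(r)$. The
same is true of $u_i^{-1}$ near $\xi^-$. Hence there are points $\xi_i^\pm$ within
$O(r)$ of $\xi^\pm$ such that $u_1\xi_2^\pm=\xi_1^\pm$ and
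$u_2\xi_1^\pm=\xi_2^\pm$. The map $h\mapsto(h\xi^+,h\xi^-)$ on $U^-U^+$ is a local
diffeomorphism at $1$, so we can choose $h_i=O(r)$ with $h_i\xi^\pm=\xi_i^\pm$.
Then $h_1^{-1}u_1h_2$ and $h_2^{-1}u_2h_1$ lie in $Z$, which defines $z_1$ and $z_2$.

Write $h_1^{-1}b_1=zn^+n^-$ with $z\in Z$ and $n^\pm\in U^\pm$ all $O(r)$. Then
\[
z\,(a_{-R}n^+a_R)(a_{-R}n^-a_R)=(m_1z_1m_1^{-1})\,O(r).
\]
Uniqueness of the decomposition $ZU^+U^-$ gives $z_1=O(r)$ and
$a_{-R}n^\pm a_R=O(r)$. The norm of $\Ad(a_{-t})\log n^\pm$ is monotone in $t$, so
$a_{-t}h_1^{-1}b_1a_t=O(r)$ for $0\le t\le R$. The case $i=2$ is the same.
\end{proof}

\subsection{Pants and wheels}\label{ss:models}
We use two oriented hyperbolic surfaces with geodesic boundary, the \emph{models}.
The \emph{model pants} has three boundary curves of length $2R$, its \emph{cuffs}.
The \emph{model wheel} is the $N$-fold cyclic cover of the pants with boundary
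lengths $2R/N$, $2R/N$, $2R$ in which the long curve has $N$ lifts, the
\emph{cuffs}, and each short curve has one, a \emph{rim}. All $N+2$ boundary curves
have length $2R$, and are oriented with the surface on their left.

In both models the cuffs $\alpha_k$ are cyclically ordered, and $\alpha_k$ is joined
to $\alpha_{k+1}$ by a short common perpendicular, a \emph{seam}. By hyperbolic
trigonometry, its length $\eta$ is such that $\sinh(\eta/2)\sinh(R/2)$ equals $1/2$
for the pants and $\cosh(R/N)$ for the wheel. So $\eta$ is comparable to
$e^{-R/2}$. The seams cut the model into two halves, and cut $\alpha_k$ into two
arcs of length $R$. Let $p_k$ and $p_k'$ be the midpoints of these arcs, in the
first and second half respectively. In the wheel, $p_k$ is the endpoint of a common
perpendicular from the first rim. Its length $d_0$ satisfies
$\sinh(R/N)\sinh d_0=\cosh(\eta/2)$, so
\begin{equation}\label{depth}
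d_0=\tfrac32H-\log R+O(1).
\end{equation}

\emph{Band $k$} is the geodesic quadrilateral $p_kp_k'p_{k+1}'p_{k+1}$ around the
seam from $\alpha_k$ to $\alpha_{k+1}$. Its two \emph{ends} $[p_k,p_{k+1}]$ and
$[p'_k,p'_{k+1}]$ have length $O(1)$ and are at distance $R-O(1)$ from each other.
Removing the bands leaves two \emph{hubs}. These are triangles in the pants, and
annuli along the rims in the wheel. The half-turn about the midpoint of a seam
preserves its band and exchanges the hubs.

Let $v_k$ and $v_k'$ be the positive unit tangent vectors to $\alpha_k$ at $p_k$ and
$p_k'$, and number the cuffs so that $v_k$ points along band $k$. In a lift of band
$k$ to $\Hy^2$,
\begin{equation}\label{band}
v_k'=v_ka_R,\quad v_{k+1}=v_{k+1}'a_R,\quad
v_{k+1}=v_k\vartheta,\quad v_k'=v_{k+1}'\vartheta,
\end{equation}
where $\vartheta\in L$ is independent of $k$ and $|\vartheta|=O(1)$. For the pants
$\vartheta^3=1$. Define an involution of $G$ by
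\[
u^*=\vartheta u^{-1}\vartheta .
\]
By \eqref{band}, $a_R^*=a_R$. Hence $(B_ra_RB_r)^*\subset B_{Cr}a_RB_{Cr}$.

The \emph{marked vector} of the cuff $\alpha_k$ is $v_k$. On each rim we mark any one
positive unit tangent vector.

\subsection{Feet and components}
Consider pairs $(g,\gamma)\in G\times\Gamma$ with
\[
g^{-1}\gamma g=za_{2R},\qquad z\in Z,\quad |z|\le1 .
\]
A \emph{foot} is such a pair, up to the action
$\gamma'(g,\gamma)=(\gamma'g,\gamma'\gamma\gamma'^{-1})$ of $\Gamma$. The number
$|z|$ depends only on the conjugacy class of $\gamma$, and we call it the
\emph{defect}. The feet over this class form a compact connected manifold
$\F_\gamma=\Gamma_\gamma\bs gZ$, where $\Gamma_\gamma$ is the (cyclic) centralizer of
$\gamma$. It inherits a metric and a Haar measure from $Z$. Its volume is $O(R)$, and
its balls of radius $\delta$ have volume $\gtrsim1$. The metric on $Z$ is
bi-invariant, so
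\[
\tau(g,\gamma)=(ga_1j,\gamma)
\]
is a measure preserving isometry of $\F_\gamma$.

Let $Q=\Delta\bs\tilde Q$ be a hyperbolic surface, with $\tilde Q\subset\Hy^2$
convex and $\Delta<L$. An \emph{$r$-map} of $Q$ consists of a homomorphism
$\rho\colon\Delta\to\Gamma$ and a Borel map $\Phi\colon\tilde Q\to G$ such that
\[
\Phi_{\lambda p}=\rho(\lambda)\Phi_p\lambda^{-1}\quad(\lambda\in\Delta),
\qquad d_p(\Phi_p,\Phi_{p'})\le r\quad\text{if } d(p,p')\le1 .
\]
Thus $\Phi_p$ is an isometry that places a neighborhood of $p$ in $X$, and it varies
slowly with $p$. This is a variant of the bounded distortion condition of
\cite[Appendix A]{KW}. We identify $(\rho,\Phi)$ with its translates
$(\gamma\rho\gamma^{-1},\gamma\Phi)$, $\gamma\in\Gamma$. For a unit vector $v\in L$
based in $\tilde Q$, put
\[
F(v)=\Phi_{vo}\,v\in G .
\]
Then $F(\lambda v)=\rho(\lambda)F(v)$, so $F$ descends to a map $T^1Q\to\Omega$.

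A \emph{component} (a \emph{pants} or a \emph{wheel}) is an $O(\delta)$-map of a
model, together with a foot $(g,\gamma)$ for each boundary curve, such that for a
lift $v$ of the marked vector
\begin{equation}\label{foot}
\gamma=\rho(va_{2R}v^{-1}),\qquad d(F(va_t),ga_t)=O(\delta)\quad(0\le t\le2R).
\end{equation}
The implied constants are the ones produced in Sections \ref{S:mix} and
\ref{S:wheel}. The defect is then $O(\delta)$, and by equivariance \eqref{foot} also
holds for $-2R\le t\le0$.

\subsection{Assemblies and the doubling trick}
An \emph{assembly} is a finite family of components with a pairing of all their
boundary curves, in which paired curves have feet of the form
\begin{equation}\label{glue}
(g,\gamma)\quad\text{and}\quad(ga_1z'w,\gamma^{-1}),\qquad z'\in Z,\quad|z'|\le5\delta .
\end{equation}
This relation is symmetric. We glue the models so that the marked vectors $v,v'$ of
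paired curves satisfy $v'=va_1w$. This gives a closed oriented hyperbolic surface.

\begin{lemma}\label{doubling}
Suppose that there is a permutation $\pi$ of the boundary curves of a finite family
of components such that, whenever $\alpha$ has foot $\phi\in\F_\gamma$, the foot of
$\pi(\alpha)$ lies in $\F_\gamma$ within $5\delta$ of $\tau\phi$. Then the family is
part of an assembly with twice as many components.
\end{lemma}

\begin{proof}
Define the \emph{mirror image} of a component on $j\tilde Q$ by
$\bar\Phi_{jp}=\Phi_pj^{-1}$ and $\bar\rho(j\lambda j^{-1})=\rho(\lambda)$, with marked
vectors $\bar v=jvj^{-1}w$. Then $\bar F(\bar va_t)=F(va_{-t})j^{-1}w$. So the mirror
image is a component, in which a foot $(g,\gamma)$ has become
$(gj^{-1}w,\gamma^{-1})$. If $\alpha$ has foot $(g,\gamma)$, then $\pi(\alpha)$ has
foot $(ga_1z'j,\gamma)$ with $|z'|\le5\delta$. Pairing $\alpha$ with the mirror image
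of $\pi(\alpha)$ gives \eqref{glue}.
\end{proof}

\subsection{Assemblies are nearly geodesic}
The following is proved in Appendix \ref{S:app}. The proof is short because $\delta$
is exponentially small in $R$, so that a factor of $R$ can be lost at no cost.

\begin{theorem}\label{localglobal}
Let $\Delta\bs\Hy^2$ be a connected component of the surface of an assembly. The maps
of its pants and wheels combine to an $O(R\delta)$-map $(\rho,\Phi)$. The homomorphism
$\rho$ is injective, and there is a smooth $\rho$-equivariant $f\colon\Hy^2\to X$ such
that:
\begin{enumerate}
\item[(a)] $f$ is $(1+O(R\delta))$-bi-Lipschitz, with second fundamental form
$O(R\delta)$;
\item[(b)] for all $p\in\Hy^2$ and $\zeta\in\partial\Hy^2$, the angle at $\Phi_pp$
between $\partial f(\zeta)$ and $\Phi_p\zeta$ is $O(R\delta)$;
\item[(c)] if $X=\Hy^n$, then $\rho(\Delta)$ is $(1+O(R\delta))$-quasi-Fuchsian.
\end{enumerate}
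\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Mixing and random components}\label{S:mix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our dynamical input is exponential mixing; see \cite[\S2.4]{KlM1} and
\cite[\S3]{KlM2}. It says that there are $q>0$ and an $L^2$ Sobolev norm $\|\cdot\|$
such that, for smooth compactly supported functions $\chi_1,\chi_2$ on $\Omega$ and
all $u\in G$,
\begin{equation}\label{mixing}
\Bigl|\int_\Omega\chi_1(x)\chi_2(xu)\,dx-\int\chi_1\int\chi_2\Bigr|
\le Ce^{-q\,d(o,uo)}\|\chi_1\|\,\|\chi_2\| .
\end{equation}

\subsection{Counting connections}
A \emph{connection} from $x\in\Omega$ to $y\in\Omega$ is an element $u\in G$ with
$xu=y$. Put
\[
\dev(u)=\min\{|b|+|b'|:u=ba_Rb'\}.
\]
For $\delta^3\le r\le\delta$, let $\psi_r$ be the multiple of $\max(0,1-\dev/r)$ with
integral $1$ on $G$. It is supported in $B_ra_RB_r$ and is invariant under $\sigma$.

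\begin{lemma}\label{connect}
We have $\psi_r(u)\ge ce^{-DR}$ if $\dev(u)\le r/2$. If $x,y\in\Omega$ have height at
most $3H$, then
\[
\sum_{u:\,xu=y}\psi_r(u)=1+O(e^{-10H}).
\]
\end{lemma}

\begin{proof}
The set $B_ra_RB_r$ has volume $O(e^{DR})$. The set $G_o\{a_t:R\le t\le R+1\}G_o$ has
volume at least $ce^{DR}$ and lies in $B_Ca_RB_C$. It is therefore covered by
$O(r^{-2\dim G})$ two-sided translates of $B_{r/4}a_RB_{r/4}$. So the normalizing
factor in $\psi_r$ is at least $ce^{-DR}$ and is $\lesssim e^{-DR}$. This proves the
first claim, and shows that
\[
|\psi_r(b^{-1}ub')-\psi_r(u)|\lesssim(|b|+|b'|)\,e^{-DR}.
\]

For the second claim we smooth, as in \cite{EM}. Put $s=e^{-(3D+11)H}$, and let $\chi$
be a smooth probability density on $B_s$ obtained by rescaling a fixed bump function.
Put $\chi_x(x')=\sum_{xb=x'}\chi(b)$, and define $\chi_y$ likewise. Unfolding gives
\[
\iint\chi(b)\chi(b')\sum_{xu=y}\psi_r(b^{-1}ub')\,db\,db'
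=\int_G\psi_r(u)\int_\Omega\chi_x(x')\chi_y(x'u)\,dx'\,du .
\]
By \eqref{orbit}, only $O(e^{DR+3DH})$ connections contribute on the left. So the left
side differs from the desired sum by $\lesssim se^{3DH}=e^{-11H}$. Also by
\eqref{orbit}, $\|\chi_x\|$ and $\|\chi_y\|$ are at most $e^{CH}$. By \eqref{mixing}
the right side is $1+O(e^{CH-qR})$, which suffices when $\kappa$ is small.
\end{proof}

\subsection{Joining two hubs}\label{ss:join}
Let $r\le\delta$. Suppose that we have an $O(r)$-map of each hub of a model $Q$, and
frames
\[
x_k=F(v_k)\,O(r),\qquad y_k=F(v_k')\,O(r)
\]
in $\Omega$. The factors $O(r)$ are part of the data, so the frames lift to $G$ when
the hubs are lifted. We call a hub with these data a \emph{framed hub}. Suppose also
that for each $k$ we have a connection $u_k=b_ka_Rb_k'$ from $x_k$ to $y_k$, with
$b_k,b_k'\in B_r$.

These data give an $O(r)$-map of $Q$, as follows. The universal cover $\tilde Q$ is a
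tree of hubs joined by bands. The map on each hub is given up to translation by
$\Gamma$. Choose it on one hub, and determine it on the others by requiring
$\tilde y_k=\tilde x_ku_k$ across each lift of band $k$. On that band let $\Phi$ be the
constant $\tilde x_kb_kv_k^{-1}$. The result is unique up to a single translation by
$\Gamma$, so it is equivariant under a homomorphism $\rho$. By \eqref{band}, the jump
of $\Phi$ is $O(r)$ at $p_k$ and at $p_k'$, and hence along both ends of the band. A
segment of length $1$ crosses at most two ends. So $\Phi$ is an $O(r)$-map.

Next we define the feet of the cuffs. Let $\gamma=\rho(v_ka_{2R}v_k^{-1})$. The cuff
$\alpha_k$ runs out along band $k$ and back along band $k-1$. Therefore
\begin{equation}\label{loop}
\tilde x_k^{-1}\gamma\tilde x_k=u_ku',\qquad u'=O(r)\,u_{k-1}^*\,O(r),
\end{equation}
where the two factors $O(r)$ depend only on the framed hubs. Apply Lemma \ref{closing}
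to $u_k$ and $u'$, with $m_1=m_2=1$, and put $g=\tilde x_kh_1$. Then $(g,\gamma)$ is a
foot of defect $O(r)$, and the last assertion of that lemma gives \eqref{foot}. We
take it as the foot of $\alpha_k$. It is the only foot $(g,\gamma)$ with
$\tilde x_k\in gU^+U^-$.

\begin{lemma}\label{random}
Suppose that the two framed hubs are random and independent, and that each $x_k$ and
$y_k$ has height at most $3H$ and a law of density $\lesssim1$ on $\Omega$. Given the
hubs, choose the connections $u_k$ independently, with probabilities proportional to
$\psi_{r'}(u_k)$, where $\delta^3\le r'\le r$. Then for each cuff $\alpha_k$:
\begin{enumerate}
\item[(a)] it represents any given conjugacy class with probability
$\lesssim e^{-2DR}$;
\item[(b)] its closed geodesic has height greater than $H$ with probability
$\lesssim e^{-DH}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{connect}, a connection $u$ is chosen with conditional probability at most
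$2\psi_{r'}(u)\lesssim e^{-DR}$.

(a) Fix $\gamma$ in the class, which we may assume has defect $O(r)$. Let
$\mathcal U\subset G$ be the set of frames based within distance $1$ of a fixed segment
of length $4R$ on its axis, so $\operatorname{vol}\mathcal U=O(R)$. Let $n(x)$ be the
number of lifts of $x\in\Omega$ to $\mathcal U$. Fix the hubs. If a pair
$(u_{k-1},u_k)$ produces the class of $\gamma$, then \eqref{loop} holds for some lift
$\tilde x_k$. After translating by a power of $\gamma$, both $\tilde x_k$ and
$\tilde y_k=\tilde x_ku_k$ lie in $\mathcal U$. These two lifts determine $u_k$, and
then $u_{k-1}$ by \eqref{loop}. So there are at most $n(x_k)n(y_k)$ such pairs, each of
probability $\lesssim e^{-2DR}$. By independence, the expectation of $n(x_k)n(y_k)$ is
$\lesssim(\operatorname{vol}\mathcal U)^2\lesssim1$.

(b) The closed geodesic stays within $O(1)$ of the projections of the segments
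$\tilde x_i[o,u_io]$, for $i=k-1,k$. The law of $(x_i,y_i)$ has density $\lesssim1$, so
by unfolding the law of $(x_i,u_i)$ is $\lesssim\psi_{r'}(u)\,dx\,du$. For fixed $u$,
cover $[o,uo]$ by $O(R)$ unit balls with centers $ho$. Each map $x\mapsto xh$ preserves
Haar measure on $\Omega$, so \eqref{cuspvol} bounds the probability by
$\lesssim Re^{-DH}$.
\end{proof}

\subsection{The feet of a random pants}\label{ss:pants}
Choose $x$ and $y$ independently and uniformly from $\{\hgt\le2H\}\subset\Omega$, a set
of volume $V\ge1/2$. On the two hubs of the model pants take $\Phi$ constant, with
\[
x_k=F(v_k)=x\vartheta^k,\qquad y_k=F(v_k')=y\vartheta^{-k}.
\]
Join them as in Lemma \ref{random}, with $r=r'=\delta$. Here $u'=u_{k-1}^*$ in
\eqref{loop}. Let $\mu_P$ be the law of the resulting pants, and fix $C_0$ such that its
cuffs always have defect at most $C_0\delta$.

Call a conjugacy class \emph{admissible} if it has defect at most $C_0\delta$ and height
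at most $H$. Let $\F$ be the union of the $\F_\gamma$ over admissible classes. For a
measure $\mu$ on components, define a measure $\partial\mu$ on $\F$ by letting
$\partial\mu(A)$ be the $\mu$-integral of the number of feet in $A$.

\begin{theorem}\label{feet}
There are a constant $0<c_0<C_0$ and a $\tau$-invariant measure $\nu_0$ on $\F$ such that
$\partial\mu_P$ has density $1+O(e^{-10H})$ with respect to $\nu_0$. For every admissible
$\gamma$ we have $\nu_0(\F_\gamma)\lesssim e^{-2DR}$. If $\gamma$ has defect at most
$c_0\delta$, then $\nu_0$ has density $\gtrsim e^{-2DR}$ everywhere on $\F_\gamma$.
\end{theorem}

\begin{proof}
Write $\psi=\psi_\delta$. By Lemma \ref{connect}, a triple of connections is chosen with
probability $(1+O(e^{-10H}))\prod_i\psi(u_i)$. The foot of $\alpha_k$ does not depend on
$u_{k+1}$, and the sum over $u_{k+1}$ is another factor $1+O(e^{-10H})$. If the foot lies
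in $\F$, then $x$ and $y$ have height at most $H+O(1)$, so we may drop the restriction on
their heights. Thus, up to a factor $V^{-2}(1+O(e^{-10H}))$, the law of the foot on $\F$
comes from the measure
\[
\int_\Omega dx_k\int_\Omega dy_k\sum_{x_ku=y_k}\ \sum_{y_ku'=x_k}\psi(u)\psi(u'^*).
\]
The integral over $y_k$ and the sum over $u$ combine to an integral over $G$. Put
\[
\Psi(h)=\int_G\psi(u)\,\psi\bigl((u^{-1}h)^*\bigr)\,du .
\]
By \eqref{loop}, the terms belonging to the class of $\gamma$ unfold to the measure
$\Psi(\tilde x^{-1}\gamma\tilde x)\,d\tilde x$ on $\Gamma_\gamma\bs G$. The foot is
obtained by writing $\tilde x=gn$ with $n\in U^+U^-$. So the density at a foot with
$g^{-1}\gamma g=za_{2R}$ is
\[
\Theta(z)=\int_{U^+U^-}\Psi(n^{-1}za_{2R}n)\,dn .
\]
Let $\nu_0$ have density $3V^{-2}\Theta(z)$. This gives the comparison with
$\partial\mu_P$, and Lemma \ref{random}(a) then bounds $\nu_0(\F_\gamma)$.

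The automorphism $\sigma$ preserves $\psi$ and the Haar measures of $G$ and $U^\pm$, and
it fixes $\vartheta$ and $a_{2R}$. Hence $\Theta\circ\sigma=\Theta$. The map $\tau$
replaces $z$ by $j^{-1}zj$, which is $\sigma(z)$ by \eqref{sigma}. So $\nu_0$ is
$\tau$-invariant.

Finally let $|z|,|n|,|b|\le c_0\delta$, and put $u=n^{-1}a_Rb$. Then
$u^{-1}n^{-1}za_{2R}n=b^{-1}a_Rzn$. If $c_0$ is small, both $u$ and $(b^{-1}a_Rzn)^*$ have
$\dev\le\delta/2$. Integrating over $b$ and $n$ and using Lemma \ref{connect} gives
$\Theta(z)\gtrsim e^{-2DR}$.
\end{proof}

We call an admissible class \emph{accurate} if its defect is at most $c_0\delta$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Wheel Theorem}\label{S:wheel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The next theorem plays the role of the randomized umbrellas of \cite[\S4]{KW}.

\begin{theorem}\label{wheel}
For each $\phi\in\F$ there is a probability measure $W_\phi$ on wheels, depending
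measurably on $\phi$, such that:
\begin{enumerate}
\item both rims have foot $\phi$;
\item every cuff represents an accurate admissible class;
\item the expected number of cuffs in any given class is $\lesssim Ne^{-2DR}$.
\end{enumerate}
\end{theorem}

We will build a random framed hub that satisfies the hypotheses of Lemma \ref{random},
and join two independent copies of it.

\subsection{Spheres and horoballs}
Let $\mathsf b$ be the signed depth function of a horoball centered at $\xi$, and let
$p_T$ be the point at distance $T$ on the ray from $p$ to $\zeta\in\partial X$. Because
triangles in $X$ are thin,
\begin{equation}\label{busemann}
\mathsf b(p_T)=\mathsf b(p)+\min\bigl(T,\,2(\xi|\zeta)_p-T\bigr)+O(1),
\end{equation}
where $(\xi|\zeta)_p$ is the Gromov product. We recall two more standard facts. The set
$\{\zeta:(\xi|\zeta)_p\ge m\}$ has visual measure at $p$ comparable to $e^{-Dm}$, for
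$m\ge0$. And since $X$ is $\mathrm{CAT}(-1)$,
\begin{equation}\label{angle}
e^{-(\xi|\zeta)_p}\ge\sin\tfrac12\angle_p(\xi,\zeta).
\end{equation}
The next lemma is a version of Sullivan's disjoint spheres argument \cite{Su}.

\begin{lemma}\label{shadow}
Let $p\in X$ and $T,t\ge0$. The probability that a uniformly random point at distance $T$
from $p$ has depth at least $t$ in one of our horoballs not containing $p$ is
$O(e^{-Dt})$.
\end{lemma}

\begin{proof}
Let $C'>0$ bound the error in \eqref{busemann}, and put $T'=T-t+2C'$. Consider a horoball
at distance $s\ge0$ from $p$, centered at $\xi$, in which the sphere reaches depth $t$.
Then $T\ge s+t$, so $T'\ge s+2C'$. The rays that have depth at least $t$ in it at time $T$
satisfy $2(\xi|\zeta)_p\ge T+s+t-C'$. They have measure $O(e^{-D(T+s+t)/2})$. On the other
hand, the rays with $2(\xi|\zeta)_p\ge T'+s+2C'$ are inside the horoball at time $T'$.
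They have measure at least $ce^{-D(T+s-t)/2}$. These last sets of rays are disjoint for
distinct horoballs, so summing over horoballs proves the lemma.
\end{proof}

\subsection{The construction of the hub}
Let $\phi=(g,\gamma)$, with $g^{-1}\gamma g=za_{2R}$ and $|z|\le C_0\delta$. Put
$r=\delta/R$ and $z_0=\exp(\frac1{2R}\log z)=O(r)$. The frames
\[
g_i=gz_0^{\,i}a_i\qquad(i\in\Z)
\]
are based on the axis of $\gamma$, so they have height at most $H$. They satisfy
$g_{i+1}=g_ia_1z_0$ and $g_{i+2R}=\gamma g_i$.

Lift the hub to the half-plane on the left of the axis $\{a_to\}$, so that the deck group
is generated by $a_{2R}$ and the marked vector of the rim is $1$. The normal rays at the
points $a_io$ end at points $\zeta_i=a_i\zeta_0$. They cut the half-plane into strips, the
$i$th strip lying between the rays to $\zeta_i$ and $\zeta_{i+1}$. We will move each strip
by a random isometry, in such a way that neighboring strips still share their ideal vertex.

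Since $G$ is transitive on pairs of distinct boundary points, there are local coordinates
near $1\in G$ of the form
\[
\beta\mapsto(\beta\zeta_0,\ \beta\zeta_1,\ s(\beta))\in
\partial X\times\partial X\times\R^{\dim Z},\qquad s(1)=0 .
\]
For $i\in\Z/2R\Z$, choose $\omega_i$ uniformly in the ball of radius $r$ about $\zeta_0$ in
$\partial X$, and $s_i$ uniformly in the ball of radius $r$ about $0$, all independently.
Let $\beta_i$ have coordinates $(\omega_i,\ a_1z_0\omega_{i+1},\ s_i)$. Then
$\beta_i=O(r)$, and its law has density $O(r^{-\dim G})\lesssim1$. On the $i$th strip put
\[
\Phi=\Phi^i:=g_i\beta_ia_{-i}.
\]

\begin{lemma}\label{hubmap}
This is an $O(r)$-map of the hub, and \eqref{foot} holds on the rim with the foot $\phi$.
\end{lemma}

\begin{proof}
Equivariance holds because $\Phi^{i+2R}=\gamma\Phi^ia_{-2R}$. At $p=a_io$ we have
\[
d_p(\Phi^{i-1},\Phi^i)=d(g_{i-1}\beta_{i-1}a_1,\ g_i\beta_i)=O(r).
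\]
Also $\Phi^{i-1}\zeta_i=g_{i-1}a_1z_0\omega_i=g_i\omega_i=\Phi^i\zeta_i$, so
$(\Phi^{i-1})^{-1}\Phi^i$ fixes $\zeta_i$. The stabilizer of $\xi^+$ has Lie algebra
$\g_0\oplus\g_1\oplus\g_2$, on which $\Ad(a_{-t})$ has norm at most $1$ for $t\ge0$.
Conjugating $\zeta_i$ to $\xi^+$, we conclude that $d_p(\Phi^{i-1},\Phi^i)=O(r)$ for all $p$
on the ray from $a_io$ to $\zeta_i$. A segment of length $1$ meets at most two of these
rays, so $\Phi$ is an $O(r)$-map. Finally, for $i\le t<i+1$ and $0\le i\le2R$,
\[
F(a_t)=g_i\beta_ia_{t-i}=ga_tz_0^{\,i}\,O(r)=ga_t\,O(\delta).\qedhere
\]
\end{proof}

\subsection{The height and distribution of the hub}
Call a frame $h\in G$ \emph{steep} if $ho$ lies in one of our horoballs, and the ray from
$ho$ to its center makes an angle less than $e^{-H/10}$ with the plane $h\Hy^2$.

The law of $g_i\beta_i$ is $\lesssim$ Haar measure on the frames based within distance $1$
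of $g_io$. For that measure, the frame is uniformly distributed once its base point is
fixed. A great circle has positive codimension in the unit tangent sphere, since
$\dim X\ge3$. So $g_i\beta_i$ is steep with probability $\lesssim e^{-H/10}$. There are only
$2R$ values of $i$ to consider. Hence with probability at least $1/2$ none of these frames
is steep, and from now on we condition on this event.

\begin{lemma}\label{hubheight}
Choose $b_k$ uniformly in $B_r$, independently of everything else, and put
$x_k=F(v_k)b_k\in\Omega$. Then $x_k$ has height at most $3H$, and its law has density
$\lesssim1$.
\end{lemma}

\begin{proof}
Suppose that $p_k$ lies in the $i$th strip, and write $h=g_i\beta_i$ and $p=a_{-i}p_k$. The
base point of $F(v_k)$ is $hp$. The point $p\in\Hy^2$ is not random, and
$T:=d(o,p)=d_0+O(1)$. Since $\hgt(ho)\le H+1$, the bound $3H$ follows from \eqref{depth}.

If $ho$ lies in a horoball, then because $h$ is not steep, \eqref{busemann} and
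\eqref{angle} show that the signed depth of $hp$ in that horoball is at most
\[
H+\tfrac15H-T+O(1)<0 .
\]
So only horoballs not containing $ho$ can contain $hp$. Comparing the law of $h$ with Haar
measure as above, and applying Lemma \ref{shadow}, we get
\[
\mathbb P\bigl(\hgt F(v_k)\ge t\bigr)\lesssim e^{-Dt}\qquad\text{for all }t.
\]
The density of $x_k$ at $y$ is the expected number of $b\in B_r$ with $F(v_k)b=y$, divided
by $\operatorname{vol}B_r$. That number is $O(e^{D\hgt(y)})$ by \eqref{orbit}, and it is
zero unless $\hgt F(v_k)\ge\hgt(y)-1$. So the density is $\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wheel}]
Use two independent copies of this random framed hub for the two hubs of the model wheel.
Join them as in Lemma \ref{random}, with $r'=r=\delta/R$. Both rims have foot $\phi$. The
cuffs have defect $O(\delta/R)$, which is less than $c_0\delta$. By Lemma
\ref{random}(b), the probability that some cuff has height greater than $H$ is
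\[
\lesssim Ne^{-DH}\lesssim e^{-H/2},
\]
and so is less than $1/2$. Let $W_\phi$ be the law of the wheel conditioned on there being
no such cuff. Then (1) and (2) hold, and (3) follows from Lemma \ref{random}(a).
Measurability follows by choosing the representatives $(g,\gamma)$ measurably.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Matching and the proof of the main theorem}\label{S:match}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A nearly balanced measure}

\begin{lemma}\label{balanced}
There are a measure $\mu$ on components, of total mass $|\mu|\in[1/2,2]$, and a
$\tau$-invariant measure $\nu$ on $\F$, with the following properties. All feet of
$\mu$-almost every component lie in $\F$. For each admissible $\gamma$, if $m_\gamma$ is the
infimum of the $\nu$-measures of balls of radius $\delta$ in $\F_\gamma$, then
\[
m_\gamma\ge e^{-3DR}\qquad\text{and}\qquad|\partial\mu-\nu|(\F_\gamma)\le m_\gamma/4 .
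\]
\end{lemma}

\begin{proof}
Write $\mu_P=\mu_{\rm low}+\mu_{\rm high}$, where $\mu_{\rm high}$ is carried by the pants
that have a cuff of height greater than $H$. By Lemma \ref{random}(b),
$|\mu_{\rm high}|\lesssim e^{-2H}$. Let $\Lambda$ be $e^{-2DR}$ times Haar measure on $\F$.
Every closed geodesic meets the compact part, so by \eqref{orbit} there are $O(e^{2DR})$
admissible classes. Hence $\Lambda(\F)=O(R)$. Put
\[
\nu_1=\partial\mu_{\rm high}+e^{-2H}\Lambda,\qquad
\mu=\mu_{\rm low}+\frac12\int_\F W_\phi\,d\nu_1(\phi),\qquad
\nu=\nu_0+e^{-2H}\Lambda .
\]
Then $\nu_1(\F)\lesssim e^{-2H}$, so $|\mu|$ is close to $1$. The rims of the wheels
contribute exactly $\nu_1$ to $\partial\mu$. Thus
\[
\partial\mu-\nu=(\partial\mu_P-\nu_0)+\nu_2,
\]
where $\nu_2$ is the contribution of the cuffs of the wheels. By Theorem \ref{feet},
\[
|\partial\mu_P-\nu_0|(\F_\gamma)\lesssim e^{-10H}e^{-2DR}.
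\]
If $\gamma$ is not accurate, then $\nu_2(\F_\gamma)=0$, while the term $e^{-2H}\Lambda$ gives
$m_\gamma\gtrsim e^{-2H}e^{-2DR}$. If $\gamma$ is accurate, then Theorem \ref{wheel} gives
\[
\nu_2(\F_\gamma)\lesssim e^{-2H}Ne^{-2DR}\lesssim e^{-H/2}e^{-2DR},
\]
while Theorem \ref{feet} gives $m_\gamma\gtrsim e^{-2DR}$. In both cases the lemma follows.
\end{proof}

\subsection{Sampling and matching}

\begin{lemma}\label{hall}
Let $\tau$ be an isometry of a compact connected metric space $Y$. Let $\nu$ be a finite
$\tau$-invariant measure that gives every ball of radius $\delta$ mass at least $m$.
Partition $Y$ into finitely many Borel cells $I$ of diameter at most $\delta$, and let $S$ be
a finite multiset in $Y$ with
\[
\sum_I|\#(S\cap I)-\nu(I)|\le m/2 .
\]
Then some permutation $\pi$ of $S$ satisfies $d(\pi(s),\tau s)\le5\delta$ for all $s\in S$.
\end{lemma}

\begin{proof}
Write $\mathcal N_t$ for the closed $t$-neighborhood. By Hall's theorem it is enough to show
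that $\#(S\cap\mathcal N_{5\delta}(\tau A))\ge\#A$ for each nonempty $A\subset S$. This is
clear if $\mathcal N_{5\delta}(\tau A)=Y$. Otherwise, by connectedness, some point has
distance exactly $3\delta$ from $\tau A$. The ball of radius $\delta$ about it lies in
$\mathcal N_{4\delta}(\tau A)\setminus\mathcal N_\delta(\tau A)$. Therefore
\[
\#(S\cap\mathcal N_{5\delta}(\tau A))\ge\nu(\mathcal N_{4\delta}(\tau A))-\frac m2
\ge\nu(\mathcal N_\delta(\tau A))+\frac m2=\nu(\mathcal N_\delta(A))+\frac m2\ge\#A.\qedhere
\]
\end{proof}

\begin{theorem}\label{assembly}
Every pants $P$ with admissible cuffs belongs to an assembly whose surface has Euler
characteristic at least $-e^{14DR}$.
\end{theorem}

\begin{proof}
Partition each $\F_\gamma\subset\F$ into $\lesssim1$ cells of diameter at most $\delta$.
There are $\lesssim e^{2DR}$ cells in all. Draw $J=\lceil e^{13DR}\rceil$ components
independently from $\mu/|\mu|$. Let $S$ be the multiset of their feet, and put
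$t=J/|\mu|\ge J/2$. For each cell $I$, the count $\#(S\cap I)$ has mean $t\,\partial\mu(I)$
and variance at most $J(N+2)^2$. So the sum
\[
\sum_I|\#(S\cap I)-t\,\partial\mu(I)|
\]
has expectation at most $e^{3DR}\sqrt J$. Fix a sample for which it is at most this number,
and add $P$ to the sample. The sum increases by at most $3$, so it remains less than
$te^{-3DR}/4$. By Lemma \ref{balanced}, for every admissible $\gamma$,
\[
\sum_{I\subset\F_\gamma}|\#(S\cap I)-t\nu(I)|\le tm_\gamma/2 .
\]
Apply Lemma \ref{hall} to the measure $t\nu$ on each $\F_\gamma$, and then apply Lemma
\ref{doubling}. We obtain an assembly of $2(J+1)$ components, each of Euler characteristic
at least $-N$.
\end{proof}

\subsection{Constructing the surface}
It remains to choose $P$. Its position will give part (2) of Theorem \ref{main}, and the
rotational parts of two of its cuffs will give part (3). The Lie algebra of $M$ is one of
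$\mathfrak{so}(n-1)$, $\mathfrak u(n-1)$, $\mathfrak{sp}(1)\oplus\mathfrak{sp}(n-1)$ and
$\mathfrak{so}(7)$. It is therefore generated by two elements $Y_0,Y_1$, which we fix. Put
\[
m_0=\exp(\delta^2Y_0),\qquad m_1=w\exp(\delta^2Y_1)w^{-1}.
\]

\begin{lemma}\label{special}
If $g\in G$ has height at most $\log(1/\delta)$, then there is a pants $P$ with admissible
cuffs such that $F(v_0)\in\Gamma gB_\delta$, and such that the feet $(g_k,\gamma_k)$ of
$\alpha_0$ and $\alpha_1$ satisfy
\[
g_k^{-1}\gamma_kg_k=a_{2R}\,m_k\,O(\delta^3)\qquad(k=0,1).
\]
\end{lemma}

\begin{proof}
Let $x=\Gamma gb$, with $b$ uniform in $B_\delta$. By \eqref{orbit} its law has density
$\lesssim1$. Choose $y$, and the maps on the hubs, as in Section \ref{ss:pants}. Use the frames
$x_k=F(v_k)$ and $y_k=F(v_k')e_k^{-1}$, where
\[
e_0=1,\qquad e_1=m_1,\qquad e_2=\vartheta^{-1}m_0^{-1}\vartheta .
\]
Join the hubs as in Lemma \ref{random}, with $r=\delta^2$ and $r'=\delta^3$. The cuffs have
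defect $O(\delta^2)$, and with positive probability all three have height at most $H$.

Put $\hat u_k=u_ke_k$, a connection from $F(v_k)$ to $F(v_k')$. The element \eqref{loop} for
$\alpha_k$ is $\hat u_k\hat u_{k-1}^*$. With $B=B_{C\delta^3}$, we have
\[
\hat u_0,\ \hat u_0^*\in Ba_RB,\qquad \hat u_1\in Ba_Rm_1B,\qquad
\hat u_2^*=m_0u_2^*\in Ba_Rm_0B .
\]
Now apply Lemma \ref{closing} to $(\hat u_0,\hat u_2^*)$ and to $(\hat u_1,\hat u_0^*)$, and
use the uniqueness of the foot noted in Section \ref{ss:join}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By enlarging $C$ we may assume that $\e$ is small. Fix $\kappa$ small enough for all the
preceding statements, and let $R$ be the least integer with
$\delta=e^{-\kappa^2R}\le\e^2$. Then $R\delta=o(\e)$ and $e^{14DR}\le\e^{-C}$ for some
$C=C(\Gamma)$. Also $\hgt(go)\le\log(1/\e)+O(1)\le\log(1/\delta)$.

Take $P$ from Lemma \ref{special} and the assembly from Theorem \ref{assembly}. Let
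$\Delta\bs\Hy^2$ be the connected component of the surface that contains $P$. It has genus at
most $\e^{-C}$. Normalize so that $v_0$ lifts to $1\in L$ and $\Phi_o=g\,O(\delta)$. Then
Theorem \ref{localglobal} gives (1), (2) and (4).

We prove (3) for all large $R$ by contradiction. A proper real algebraic subgroup of $G$
either has a nontrivial unipotent radical, and so fixes a point of $\partial X$, or is
reductive, and so preserves a proper complete totally geodesic submanifold \cite{Mo}. The group
$\rho(\Delta)$ is discrete and nonelementary, so it fixes no boundary point. Suppose then that,
along a sequence of our examples with $R\to\infty$, it preserves such a submanifold $X'$. Then
$\partial X'$ contains the limit set, and $X'$ contains the axes of all nontrivial elements.

Lift band $0$ of $P$, together with the feet $(g_k,\gamma_k)$ of its two cuffs. The vectors
$v_0a_{R/2}$ and $v_1a_{-R/2}w$ are at the two ends of its seam, and are $O(e^{-R/2})$ apart.
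So by \eqref{foot} the frames
\[
h_0=g_0a_{R/2},\qquad h_1=g_1a_{-R/2}w
\]
are both within $O(\delta)$ of $F(v_0a_{R/2})$. The submanifolds $X_k=h_k^{-1}X'$ contain the
axis $\{a_to\}$. Along a subsequence they converge to one and the same proper totally geodesic
submanifold $X_\infty$. By Theorem \ref{localglobal}(b), applied at the base point of
$v_0a_{R/2}$, we have $\Hy^2\subset X_\infty$.

Each $X_k$ is invariant under the transvections $a_t$, and under $h_k^{-1}\gamma_kh_k\in Z$.
Hence it is invariant under the $M$-part of this element, which is
$\exp(\delta^2(Y_k+O(\delta)))$ by Lemma \ref{special}. Raising this to the power
$\lfloor t\delta^{-2}\rfloor$ and passing to the limit, we see that $\exp(tY_k)$ preserves
$X_\infty$. So $M$ preserves $X_\infty$.

Thus $\mathfrak v=T_oX_\infty\subset\mathfrak p$ contains $\mathsf a$, and contains
$E'-\theta E'$ for all $E'\in\g_1$, because $\Ad(M)E$ spans $\g_1$. The subalgebra
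$[\mathfrak v,\mathfrak v]\oplus\mathfrak v$ is invariant under $\ad\mathsf a$, so it contains
$\g_{\pm1}$ and equals $\g$. Therefore $\mathfrak v=\mathfrak p$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The lower bound on the genus}\label{S:lower}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\Gamma<\PSL_2(\C)$, and again we may assume that it is torsion free. Traces
are those of lifts to $\mathrm{SL}_2(\C)$. We use three facts from
\cite[\S\S3.1, 3.2, 3.5]{MR}. After conjugation, the matrices of $\Gamma$ have entries in a
number field. All traces in a finitely generated group are rational polynomials in the traces
of products of at most three generators. And a nonelementary Kleinian group with real traces
preserves a round circle, which is unique since it contains the limit set.

\begin{lemma}\label{liouville}
If $\gamma\in\Gamma$ is loxodromic of length at most $T$, where $T\ge1$, then either
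$\tr\gamma$ is real or $|\operatorname{Im}\tr\gamma|\ge e^{-CT}$.
\end{lemma}

\begin{proof}
Cut the closed geodesic into $O(T)$ arcs with endpoints of height $0$, each of which either
has length at most $1$ or is a single passage through a horoball. This writes a conjugate of
$\gamma$ as a product of $O(T)$ elements of a fixed finite set, and of one parabolic for each
passage. For a passage of length $s$ the parabolic is $\pm(I+k_1A_1+k_2A_2)$, where $A_1,A_2$
come from a fixed finite list of matrices and the integers $k_i$ are $O(e^s)$. It follows that
$\tr\gamma-\overline{\tr\gamma}$ lies in a fixed number field, that its Galois conjugates have
modulus at most $e^{CT}$, and that some positive integer at most $e^{CT}$ multiplies it into
an algebraic integer. A nonzero algebraic integer has norm at least $1$ in absolute value,
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
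Let $\rho\colon\Delta\to\Gamma$ be induced by a $(1+\e)$-quasiconformal conjugacy, where
$\Delta\bs\Hy^2$ has genus $\mathsf g$. Suppose $\lambda\in\Delta$ has length $\ell_0>0$. The
conjugacy descends to the quotient tori of $\lambda$ and $\rho(\lambda)$. Hence the complex
length of $\rho(\lambda)$ has a value $\ell$ within hyperbolic distance $\log(1+\e)$ of
$\ell_0$ in the right half-plane. In particular $\operatorname{Re}\ell\le2\ell_0$, so
$\ell_0\ge c$. Since $\tr\rho(\lambda)=\pm2\cosh(\ell/2)$, we also get
\begin{equation}\label{imtr}
|\operatorname{Im}\tr\rho(\lambda)|\le C\e\,e^{2\ell_0}.
\end{equation}

By comparing areas, for every $p\in\Hy^2$ and $T\ge1$ at least $ce^{T/2}/\mathsf g$ elements of
$\Delta$ move $p$ by at most $T$. A cyclic subgroup contains only $O(T)$ of them. So for
$T=C\log\mathsf g$ with $C$ large, they generate a nonelementary group, for every $p$. Let
$\Delta_p$ be generated by the elements that move $p$ by at most $T+1$.

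Suppose $\e<\mathsf g^{-C'}$, with $C'$ large. By \eqref{imtr} and Lemma \ref{liouville},
every product of at most three generators of $\rho(\Delta_p)$ has real trace. So
$\rho(\Delta_p)$ preserves a unique round circle. If $d(p,p')\le1/2$, then
$\Delta_p\cap\Delta_{p'}$ is nonelementary, and so the circles for $p$ and $p'$ agree. The
circle is thus independent of $p$. As $\Delta_{\lambda p}=\lambda\Delta_p\lambda^{-1}$, it is
invariant under $\rho(\Delta)$. So if there is no invariant circle, then
$\mathsf g\ge\e^{-1/C'}$.
\end{proof}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Assemblies are nearly geodesic}\label{S:app}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we prove Theorem \ref{localglobal}. The plane $\Hy^2$ is a tree of lifts of models,
separated by lifts of the gluing curves, which we call \emph{walls}.

\subsection{Counting walls}
The following estimate is the reason for the shear by $1$, and the idea is from \cite{KM1}.

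\begin{lemma}\label{walls}
A geodesic segment of length $1$ meets $O(R)$ walls.
\end{lemma}

\begin{proof}
Let $\ell$ be a boundary line of a lifted model. The other boundary lines project orthogonally
to disjoint open intervals in $\ell$. If $\ell$ covers a rim, then some of these intervals are
centered at points spaced $2R/N$ apart along all of $\ell$, so every interval has length $O(1)$.
If $\ell$ covers a cuff, then the lines joined to $\ell$ by seams give intervals of length
$R-O(1)$ centered at points spaced $R$ apart, so every other interval has length $O(1)$. A line
whose projection has bounded length is a definite distance from $\ell$. So there is $c>0$ such
that two boundary lines within distance $c$ are joined by a seam.

It suffices to treat a segment of small constant length $c'<c$. Suppose that it crosses the
walls $\ell_0,\dots,\ell_n$ in order, at points $q_0,\dots,q_n$. Then $\ell_i$ is joined to
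$\ell_{i+1}$ by a seam, of length $\eta_i$ comparable to $e^{-R/2}$. Let $t_i$ and $t_i'$ be
the signed distances of $q_i$ and $q_{i+1}$ from the geodesic containing this seam, counted
positively on the left as one goes from $\ell_i$ to $\ell_{i+1}$. We have
\[
\sinh d(q_i,\ell_{i+1})=\cosh t_i\,\sinh\eta_i,
\]
and likewise for $t_i'$. So $|t_i|,|t_i'|\le R/2-1$ if $c'$ is small.

By the gluing rule $v'=va_1w$, the seams on the far side of a wall are displaced by $1$ to the
left, modulo $R$, from those on the near side. This holds in both directions of crossing. Thus
$t_{i+1}\equiv t_i'-1\pmod R$, and the bounds above force $t_{i+1}=t_i'-1$. Also
$|t_i-t_i'|\le d(q_i,q_{i+1})$. Summing gives $n-1\le t_0-t_{n-1}+c'\le R$.
\end{proof}

\subsection{The global map}
Choose the map on one lifted component. Across each wall, choose the translate of the map on the
next component for which \eqref{glue} holds in $G\times\Gamma$, with a value of $z'$ fixed once
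for each gluing curve. Changing the lift of the marked vector along the wall translates both feet
by the same power of $\gamma$, so this is well defined. As in Section \ref{ss:join}, the resulting
$\Phi$ is equivariant under a homomorphism $\rho\colon\Delta\to\Gamma$. On each gluing curve we
use the values from one chosen side.

Let $F$ and $F'$ belong to the two sides of a wall, with marked vectors $v$ and $v'=va_1w$. For
$0\le t\le2R$ we have $v'a_t=va_{1-t}w$, and \eqref{foot} gives
\[
F'(v'a_t)=ga_1z'wa_t\,O(\delta)=ga_{1-t}w\,O(\delta)=F(va_{1-t})w\,O(\delta).
\]
So the two values of $\Phi_p$ are at $d_p$-distance $O(\delta)$ along a fundamental segment of the
wall. By equivariance the same is true along the whole wall. By Lemma \ref{walls}, $(\rho,\Phi)$
is an $O(\varepsilon)$-map, where $\varepsilon=R\delta$.

\subsection{Smoothing}
Fix a smooth radial probability kernel $\chi(p,q)$ on $\Hy^2$, supported where $d(p,q)\le1$. Let
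$f(p)$ be the point of $X$ that minimizes
\[
y\mapsto\int\chi(p,q)\,d(y,\Phi_qp)^2\,dq .
\]
Then $f$ is $\rho$-equivariant. To study $f$ near a given point, apply isometries so that the
point is $o$ and $\Phi_o=1$. Then $\Phi_q=O(\varepsilon)$ for $d(o,q)\le2$. So on the unit ball
the maps $p\mapsto\Phi_qp$ are $O(\varepsilon)$-close to the inclusion, in $C^k$ for each fixed
$k$. The implicit function theorem shows that $f$ is smooth and is $O(\varepsilon)$-close to the
inclusion in $C^3$. Consequently $f$ changes lengths by a factor $1+O(\varepsilon)$, has second
fundamental form $O(\varepsilon)$, and sends geodesics to curves of geodesic curvature
$O(\varepsilon)$.

Consider a unit speed curve in $X$ with geodesic curvature at most $k<1$. Let $\varphi$ be the
angle between its velocity and the direction pointing away from its initial point. Since the
sectional curvature is at most $-1$, Hessian comparison gives
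\[
(\cos\varphi)'\ge\sin^2\varphi-k\sin\varphi .
\]
Initially $\varphi=0$, so $\varphi\le\arcsin k$ for all time. The distance from the initial point
therefore grows at rate at least $\sqrt{1-k^2}$. This proves (a), and hence that $\rho$ is
injective. Applying the angle bound to the reversed curve shows that every chord from the initial
point makes an angle at most $\arcsin k$ with the initial velocity. This proves (b).

\subsection{The quasiconformal conjugacy}
Let $X=\Hy^n$. We extend $f$ along normal geodesics, following Epstein \cite{Ep}. For $p\in\Hy^2$,
restrict the differentials of the $\Phi_q$ to the normal space of $\Hy^2$ at $p$. Transport their
values from $\Phi_qp$ to $f(p)$, average with the kernel $\chi$, and project to the normal space of
$f$. Let $I_p$ be the orthogonal part of the resulting linear map. Then $I$ is an equivariant
isometry of normal bundles. In the normalization above it is $O(\varepsilon)$-close to the identity
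in $C^1$, so it preserves the normal connections up to $O(\varepsilon)$. For unit normal vectors
$\mathbf n$ and $t\ge0$, put
\[
\hat f(\exp_p(t\mathbf n))=\exp_{f(p)}(tI_p\mathbf n).
\]
In normal coordinates about a surface with shape operators $A_{\mathbf n}$, the metric of $\Hy^n$ is
\[
dt^2+|(\cosh t-\sinh t\,A_{\mathbf n})\,dp|^2+\sinh^2t\,|\nabla^\perp\mathbf n|^2 .
\]
Here $A_{\mathbf n}=0$ for $\Hy^2$, and $A_{\mathbf n}=O(\varepsilon)$ for $f$. So $\hat f$ is a local
diffeomorphism that changes lengths by a factor $1+O(\varepsilon)$. By completeness it is a covering
map, and so a bi-Lipschitz diffeomorphism of $\Hy^n$. Its boundary map is quasiconformal and
conjugates $\Delta$ to $\rho(\Delta)$.

Away from the circle $\partial\Hy^2$, which has measure zero, the boundary map sends the endpoint of
the ray along $\mathbf n$ to the endpoint of the ray along $I\mathbf n$. Rescaling the metric above
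and letting $t\to\infty$, we see that the conformal structure of the sphere pulls back to
$|(1-A_{\mathbf n})\,dp|^2+|\nabla^\perp\mathbf n|^2$ on the unit normal bundle. So the dilatation is
$1+O(\varepsilon)$ almost everywhere. This proves (c), and completes the proof of Theorem
\ref{localglobal}.\qed

\end{document}
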